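\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\X{{\mathcal X}}
\def\OO{{\mathcal O}}
\def\GG{{\mathcal G}}
\def\KK{{\mathcal K}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{A hyperbolic complex for autoequivalences\\ of Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every projective K3 surface, strict Calabi--Yau manifold or irreducible
holomorphic symplectic manifold $X$ we construct a connected
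$\delta$-hyperbolic graph on which the autoequivalences of $D^b(X)$ act with
WPD elements. Hence $\Aut D^b(X)$ is acylindrically hyperbolic modulo shifts.
\end{abstract}

\section{Introduction}

Mirror symmetry suggests that the group of autoequivalences of the derived
category of a Calabi--Yau manifold is a kind of mapping class group, and this
analogy has guided much of the work on it (see \cite{Sm}). Spherical twists
\cite{ST} take the place of Dehn twists, and spaces of stability conditions
that of Teichm\"uller space. There are notions of entropy and of pseudo-Anosov
element \cite{DHKK,FFHKL}, and in some cases a Thurston compactification
\cite{BDL}. What the dictionary lacks is the curve complex: a hyperbolic space
\cite{MM} on which the group acts with weakly properly discontinuous (WPD)
elements \cite{BFu}. To our knowledge, such an action has been available only
where the group itself has been computed, as for K3 surfaces of Picard rank
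one \cite{BB}. For K3 surfaces in general the description of the group is a
conjecture \cite{Br}, and in higher dimensions not even generators are known
in general. The action on cohomology is no substitute, since its image is
often a lattice of higher rank.

We solve this problem in all dimensions. Throughout, $X$ is a smooth complex
projective variety of dimension $n\geq2$ with trivial canonical bundle, of one
of two types:
\begin{enumerate}
\item[(S)] $H^j(X,\OO)=0$ for $0<j<n$ (K3 surfaces and strict Calabi--Yau
manifolds);
\item[(P)] $X$ is irreducible holomorphic symplectic, so that
$H^*(X,\OO)=\C[u]/(u^{n/2+1})$ with $\deg u=2$.
\end{enumerate}
Let $D=D^b(X)$, let $\Aut(D)$ be the group of exact $\C$-linear
autoequivalences up to isomorphism, and put $G=\Aut(D)/\Z[1]$. The
\emph{intersection number} of two objects is
$i(E,F)=\sum_j\dim\Hom(E,F[j])$.

\begin{main}
The nonzero objects of $D$, up to isomorphism and shift, are the vertices of a
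connected $\delta$-hyperbolic graph $\X$ on which $G$ acts isometrically, such
that
\begin{itemize}
\item $d(E,F)\leq1+\log_2\max\{1,i(E,F)\}$ for all vertices $E,F$,
\item some element of $G$ has positive translation length, and
\item every element with positive translation length satisfies WPD.
\end{itemize}
Moreover, $G$ is acylindrically hyperbolic.
\end{main}

The graph depends on the choice of a line bundle, and we do not show that a
naturally defined graph of spherical objects is hyperbolic. Still, $\X$
suffices for the usual applications. The group $\Aut(D)$ is SQ-universal and
has an infinite-dimensional space of quasi-homomorphisms. Also, a random
autoequivalence behaves like a pseudo-Anosov map: it has positive entropy, and
all intersection numbers grow under iteration at exactly that rate.

The method is the one Bestvina and Feighn devised for $Out(F_n)$ \cite{BF}. An
element with north-south dynamics determines an annulus, the crossratio of an
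invariant pairing shows that the translates of this annulus do not cross, and
a construction of Bowditch \cite{Bo} gives a hyperbolic graph. (Sun \cite{Su}
has applied the same construction to convergence groups.) Here $i$ replaces
the pairing of trees with currents. Our element $f$ is the twist in $\OO$
composed with a negative line bundle. The entropy of such elements was studied
by Fan and Ouchi \cite{Fa,Ou}. Inequalities between intersection numbers of
twisted objects were used in \cite{Ke,BK} to find free subgroups. The main new
ingredients are Lemma~\ref{convex} and Proposition~\ref{product}, which
control $f$ uniformly on \emph{all} objects.

Section 2 adapts Bowditch's construction to our setting, Section 3 analyzes
the dynamics of $f$, and Section 4 contains the proof of the Main Theorem and
the applications.

\section{Bowditch's construction}

We need a version of \cite[Section 6]{Bo} for a group $G$ acting on a set $M$
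without topology. Only finitely many annuli will separate any two points, so
we can work with points instead of triples, much as in \cite{PSZ}. We include
the short proofs.

\subsection{Annulus systems}

Fix disjoint nonempty subsets $A^-,A^+\subset M$ and a point $z\in M$ lying in
neither. The \emph{annuli} are the ordered pairs $gA=(gA^-,gA^+)$ and
$(gA^+,gA^-)$ for $g\in G$. We call $gz$ a \emph{center} of both.

An annulus $B=(B^-,B^+)$ \emph{separates} $U$ from $V$ if $U\subset B^-$ and
$V\subset B^+$. Write $B_1<B_2$ if $B_1^+\cup B_2^-=M$. Along a \emph{chain}
$B_1<\dots<B_m$ the sets $B_l^-$ strictly increase and the sets $B_l^+$
strictly decrease. Let $(U|V)$ be the maximal length of a chain of annuli
separating $U$ from $V$. It is symmetric in $U$ and $V$. We omit braces and
commas for finite sets, and we put $\rho(x,y)=(x|y)$. Two annuli $B_1,B_2$
\emph{cross} if all four sets $B_1^\pm\cap B_2^\pm$ are nonempty.

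For the rest of this section assume the following.
\begin{enumerate}
\item[(A1)] For all $x,y\in M$ there are only finitely many $g\in G$ such that
$gA$ separates $x$ from $y$.
\item[(A2)] No two annuli cross.
\end{enumerate}
By (A1), $\rho$ is finite.

\begin{lemma}\label{chains}
\begin{enumerate}
\item[(1)] Let $B_1<\dots<B_m$ separate $x$ from $y$, and let $r\geq0$ be an
integer. If $\rho(x,x')\leq r$ then $x'\in B_l^-$ for $l\geq r+2$. If
$\rho(y,y')\leq r$ then $y'\in B_l^+$ for $l\leq m-r-1$.
\item[(2)] $(x|yt)+(xt|y)-2\leq\rho(x,y)\leq(x|yt)+(xt|y)+1$.
\item[(3)] $(o|xt)\geq\min\{(o|xy),(o|yt)\}-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $x'\notin B_l^-$ then $x'\in B_{l-1}^+$, so $\rho(x,x')\geq l-1$. The
second statement is symmetric.

(2) Given a chain separating $x$ from $y$, let $s$ be the number of its
members with $t\in B_l^+$. Then $t\in B_l^-$ for $l\geq s+2$, which gives the
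upper bound. For the lower bound, let $B_1<\dots<B_p$ separate $x$ from
$\{y,t\}$ and let $C_1<\dots<C_q$ separate $\{x,t\}$ from $y$. We may assume
$p,q\geq2$. A point outside $B_{p-1}^+\cup C_2^-$ would lie in
$B_p^-\cap C_1^+$, and together with $x,t,y$ it would show that $B_p$ and
$C_1$ cross. So $B_1<\dots<B_{p-1}<C_2<\dots<C_q$.

(3) Let $B_1<\dots<B_p$ separate $o$ from $\{x,y\}$ and let $C_1<\dots<C_p$
separate $o$ from $\{y,t\}$, where $p\geq2$. We are done if $t\in B_{p-1}^+$
or $x\in C_{p-1}^+$. Otherwise $t\in B_p^-$ and $x\in C_p^-$, and the points
$o,x,y,t$ show that $B_p$ and $C_p$ cross.
\end{proof}

\subsection{The hyperbolic graph}

\begin{prop}\label{quasi}
There is a constant $k$ such that:
\begin{itemize}
\item $\rho(x,y)\leq\rho(x,t)+\rho(t,y)+1$ for all $x,y,t$;
\item the Gromov products of $\rho$ satisfy the four-point condition with
constant $k$;
\item if $m=\rho(x,y)$, there is a sequence $x=z_0,z_1,\dots,z_{m+1}=y$ with
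$z_1,\dots,z_m\in Gz$ and $\big|\rho(z_l,z_{l'})-|l-l'|\big|\leq k$ for all
$l,l'$.
\end{itemize}
\end{prop}

\begin{proof}
The first item follows from Lemma~\ref{chains}(2). The same lemma shows that
the Gromov product of $x$ and $y$ at $o$ is within $3$ of $(o|xy)$. So the
second item follows from Lemma~\ref{chains}(3).

Fix $z^\pm\in A^\pm$ and let $r=\max\rho(z,z^\pm)$. Suppose an annulus $B$
with center $w=gz$ separates $x$ from $y$. If a chain $C_1<\dots<C_{r+2}$
separated $w$ from $\{x,y\}$, then $C_{r+2}^-$ would contain both points
$gz^\pm$ by Lemma~\ref{chains}(1), and $C_{r+2}$ would cross $B$. So
$(w|xy)\leq r+1$. Three applications of Lemma~\ref{chains}(2) now give
\begin{equation}\label{center}
\rho(x,w)+\rho(w,y)\leq\rho(x,y)+\kappa,\qquad\kappa=2r+6.
\end{equation}

Take a chain $B_1<\dots<B_m$ separating $x$ from $y$, and let $z_l$ be a
center of $B_l$. Then $z_l\in B_j^+$ for $j<l$ and $z_l\in B_j^-$ for $j>l$.
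Hence $\rho(z_l,z_{l'})\geq l'-l-1$ for $l<l'$. By \eqref{center} it follows
that $\rho(x,z_{l'})\leq l'+\kappa$. For $1\leq l<l'$ the annulus $B_l$
separates $x$ from $z_{l'}$, so \eqref{center} also gives
$\rho(z_l,z_{l'})\leq l'-l+2\kappa+1$.
\end{proof}

Proposition~\ref{quasi} says that $(M,\rho)$ is a hyperbolic path
quasi-metric space. For such a space and any large $R$, the graph with vertex
set $M$ and an edge between $x$ and $y$ whenever $\rho(x,y)\leq R$ is
connected and hyperbolic (\cite[Section 3]{Bo}; see also
\cite[Section 2.3]{BF}). Call this graph $\X$. Taking $R\geq k+1$, its metric
$d$ satisfies
\begin{equation}\label{qi}
\frac{\rho}{R+1}\leq d\leq\rho+1.
\end{equation}

\section{North-south dynamics on $D$}

\subsection{The intersection pairing}

Write $\Hom^*(E,F)=\bigoplus_j\Hom(E,F[j])$. The pairing $i$ is invariant
under $\Aut(D)$, ignores shifts and is subadditive on exact triangles. It is
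symmetric by Serre duality. Let $\langle V\rangle$ denote the smallest thick
subcategory containing $V$. By subadditivity,
\begin{equation}\label{thick}
U\in\langle V\rangle\quad\Longrightarrow\quad
i(U,\,\cdot\,)\leq C\,i(V,\,\cdot\,)\ \text{ for some constant }C.
\end{equation}

Let $L$ be a very ample line bundle, to be specified in Section~\ref{axis}. We
write $L^tE$ for $L^{\otimes t}\otimes E$. From now on $C$ denotes constants
that depend only on $X$ and $L$. Put
\[
\GG=\OO\oplus L^{-1}\oplus\dots\oplus L^{-n},\qquad |E|=i(\GG,E).
\]
Both $\GG$ and $\GG^\vee$ generate $D$ as a thick subcategory
\cite[Theorem 4]{Or2}. An external product of such generators generates the
derived category of the product \cite[Section 3.4]{BvdB}. For $t\geq1$ let
$h(t)=\dim H^0(L^t)$. By Kodaira vanishing and Serre duality,
$\Hom^*(\OO,L^t)$ is concentrated in degree $0$ and $\Hom^*(\OO,L^{-t})$ in
degree $n$, and both have dimension $h(t)$.

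The next lemma uses an argument from \cite{DHKK}.

\begin{lemma}\label{upper}
$i(E,L^tF)\leq C(1+|t|)^n\,|E|\,|F|$ for all $E,F\in D$ and $t\in\Z$.
\end{lemma}

\begin{proof}
Let $\Phi_K$ be the Fourier--Mukai functor with kernel $K$. The function
$K\mapsto i(E,\Phi_KF)$ is subadditive on triangles and additive on direct
sums. It equals $i(E,F)$ at $K=\OO_\Delta$ and $|E|\,|F|$ at
$K=\GG^\vee\boxtimes\GG$. Since
$\OO_\Delta\in\langle\GG^\vee\boxtimes\GG\rangle$, the case $t=0$ follows.
That case gives $|L^tF|=i(L^{-t}\GG,F)\leq C|L^{-t}\GG|\,|F|$. Finally
$|L^{-t}\GG|\leq C(1+|t|)^n$, because $h$ is a polynomial of degree $n$.
\end{proof}

In particular $|E|>0$ when $E\neq0$.

\subsection{Some facts about twists}

There is an autoequivalence $T$ of $D$ that fits into exact triangles
\[
Z(F)\to F\to TF
\]
and sends $\OO$ to a nontrivial shift of $\OO$. In case (S) it is the
spherical twist \cite{ST}: here $Z(F)=\Hom^*(\OO,F)\otimes\OO$, and
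$Z(F)\to F$ is evaluation. In case (P) it is the $\mathbb P$-twist \cite{HT}:
here $Z(F)$ is the cone of the map
\[
\Hom^*(\OO,F)\otimes\OO[-2]\to\Hom^*(\OO,F)\otimes\OO
\]
given by the difference of the actions of $u$ on the two factors, and
$Z(F)\to F$ is induced by evaluation. We treat K3 surfaces as case (S). Put
$\eta=(n+1)^{-2}$.

\begin{lemma}\label{twist}
Let $E,F\in D$.
\begin{enumerate}
\item[(1)] $\langle\OO\oplus TF\rangle=\langle\OO\oplus F\rangle$, and
$|i(E,TF)-i(E,F)|\leq2\,i(E,\OO)\,i(\OO,F)$.
\item[(2)] The composition map
$c_{E,F}:\Hom^*(\OO,F)\otimes\Hom^*(E,\OO)\to\Hom^*(E,F)$ satisfies
\[
\rank c_{E,F}+i(E,TF)\geq\eta\,i(E,\OO)\,i(\OO,F).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The object $Z(F)$ is built from at most $2\,i(\OO,F)$ shifts of $\OO$, which
gives (1).

For (2), note that the kernel of $\Hom^*(E,Z(F))\to\Hom^*(E,F)$ has dimension
at most $i(E,TF)$. In case (S) this map is $c_{E,F}$, and we are done. In case
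(P) the long exact sequence of the cone embeds
\[
W=\Hom^*(\OO,F)\otimes_{\C[u]}\Hom^*(E,\OO)
\]
in $\Hom^*(E,Z(F))$, and the resulting map $W\to\Hom^*(E,F)$ is composition.
So $\rank c_{E,F}+i(E,TF)\geq\dim W$. Now $W$ surjects onto the tensor product
of the two factors reduced modulo $u$. Since $u^{n+1}=0$, reduction modulo $u$
divides each dimension by at most $n+1$.
\end{proof}

\subsection{The axis of $f$}\label{axis}

Take $L=H^N$ with $H$ very ample, and set $\Lambda=\eta\,h(1)-1$. For $s\geq1$
the function $\dim H^0(H^s)$ is a polynomial of degree $n$ with positive
values. So $h(t)\leq C_0t^nh(1)$ with $C_0$ independent of $N$. Hence
$\sum_{a,b\geq1}h(a+b)\Lambda^{-a-b}=O(h(1)\Lambda^{-2})$ tends to $0$ as
$N\to\infty$. Fix $N$ so that
\begin{equation}\label{choice}
\Lambda\geq2\qquad\text{and}\qquad
4\sum_{a,b\geq1}h(a+b)\Lambda^{-a-b}\leq\frac\eta4.
\end{equation}
Define
\[
f(E)=T(L^{-1}E),\qquad S_j=f^j(\OO),\qquad\ell_j(E)=i(E,S_j).
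\]
Thus $S_0=\OO$ and $S_1=TL^{-1}$, while $S_{-1}$ is a shift of $L$. Also
$\ell_j(fE)=\ell_{j-1}(E)$. We think of the sequence $(S_j)$ as the axis of
$f$.

\begin{lemma}\label{generate}
For every $j$, the objects $S_j,\dots,S_{j+n}$ generate $D$.
\end{lemma}

\begin{proof}
Suppose that $S_0,\dots,S_m$ and $\OO,L^{-1},\dots,L^{-m}$ generate the same
thick subcategory. Apply $f$, adjoin $\OO$ and use Lemma~\ref{twist}(1). This
gives the same statement for $m+1$. So $S_0,\dots,S_n$ generate $D$. Now
translate by $f^j$.
\end{proof}

\begin{lemma}\label{convex}
$\ell_{j-1}(E)+\ell_{j+1}(E)\geq(\Lambda+1)\,\ell_j(E)$ for all $E$ and $j$.
\end{lemma}

\begin{proof}
We may take $j=0$. Let $V=H^0(L)$. Choose points $p_1,\dots,p_{h(1)}\in X$,
and trivializations of $L$ at these points, such that evaluation
$V\to\C^{h(1)}$ is an isomorphism. By Serre duality, the functional
$s\mapsto\sum_ls(p_l)$ on $H^0(L^2)$ is a morphism $\varphi:L\to L^{-1}[n]$.
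Composition with $\varphi$ is the map
\[
V=\Hom(\OO,L)\to\Hom(\OO,L^{-1}[n])=V^*
\]
associated with the nondegenerate form $\sum_ls(p_l)s'(p_l)$. So every element
of $\Hom^*(\OO,L^{-1})$ factors through $\varphi$. Therefore the image of
$c_{E,L^{-1}}$ lies in $\varphi\circ\Hom^*(E,L)$, and
$\rank c_{E,L^{-1}}\leq\ell_{-1}(E)$. Lemma~\ref{twist}(2) with $F=L^{-1}$ now
gives $\ell_{-1}(E)+\ell_1(E)\geq\eta\,h(1)\,\ell_0(E)$.
\end{proof}

Let $E\neq0$. Then $\ell_j(E)$ is a convex sequence of nonnegative integers,
so it attains its minimum on an interval. If this interval has three or more
elements, the minimum is $0$ by Lemma~\ref{convex}. But there cannot be $n+1$
consecutive zeros, by Lemma~\ref{generate}. So the interval has at most $n$
elements. Call the smallest one $\pi(E)$, the \emph{projection} of $E$ to the
axis. Lemma~\ref{convex} gives
\begin{equation}\label{growth}
\ell_{j+1}(E)\geq\Lambda\ell_j(E)\ \text{ for }j>\pi(E),\qquad
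\ell_{j-1}(E)\geq\Lambda\ell_j(E)\ \text{ for }j<\pi(E).
\end{equation}
In particular $\ell_j(E)\geq\Lambda^{|j-\pi(E)|-n}$ whenever
$|j-\pi(E)|\geq n$.

We have $\pi(fE)=\pi(E)+1$. This is the form that north-south dynamics takes
here. Also $\pi(S_j)=j$, because
$\ell_0(\OO)\leq n+1<h(1)=\ell_{\pm1}(\OO)$.

\begin{prop}\label{product}
There is an integer $K_0$ with the following property. Let $j\in\Z$, and let
$E,F$ be nonzero objects whose projections are at distance at least $K_0$ from
$j$.
\begin{enumerate}
\item[(1)] $\ell_j(E)\geq4/\eta$.
\item[(2)] If $\pi(E)$ and $\pi(F)$ are on the same side of $j$, then
$i(E,F)\leq\frac\eta4\,\ell_j(E)\ell_j(F)$.
\item[(3)] If they are on opposite sides of $j$, then
\[
\tfrac\eta2\,\ell_j(E)\ell_j(F)\leq i(E,F)\leq3\,\ell_j(E)\ell_j(F).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may take $j=0$. Let $K_0=k+n+2$, where $k$ is large. The constants $C$
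below do not depend on $k$. Item (1) holds because
$\ell_0(E)\geq\Lambda^{k}$.

Suppose $\pi(E)\leq-K_0$. By \eqref{growth},
$\ell_{-a}(E)\leq\Lambda^{-a}\ell_0(E)$ for $0\leq a\leq k+n+1$. Since
$S_{-n},\dots,S_0$ generate $D$, \eqref{thick} gives
\begin{equation}\label{left}
|f^kE|\leq C\sum_{a=k}^{k+n}\ell_{-a}(E)\leq C\Lambda^{-k}\ell_0(E).
\end{equation}
Similarly, if $\pi(F)\geq K_0$ then $\ell_b(F)\leq\Lambda^{-b}\ell_0(F)$ for
$0\leq b\leq k+n+1$. Using $S_0,\dots,S_n$ we get
\begin{equation}\label{right}
|f^{-k-1}F|\leq C\Lambda^{-k}\ell_0(F).
\end{equation}
For (2), apply $f^k$ or $f^{-k-1}$ to both objects. Lemma~\ref{upper} then
gives $i(E,F)\leq C\Lambda^{-2k}\ell_0(E)\ell_0(F)$, which is enough when $k$
is large.

For (3), assume $\pi(E)\leq-K_0$ and $\pi(F)\geq K_0$. We claim that
untwisting $F$ removes most of the intersection:
\begin{equation}\label{claim}
i(E,T^{-1}F)\leq\tfrac\eta2\,\ell_0(E)\ell_0(F).
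\end{equation}
This suffices. Indeed, $i(\OO,T^{-1}F)=\ell_0(F)$, and the rank of
$c_{E,T^{-1}F}$ is at most $i(E,T^{-1}F)$. So the two parts of
Lemma~\ref{twist}, applied to $E$ and $T^{-1}F$, give the two bounds in (3).

To prove \eqref{claim}, write $U_m=L^{-m}f^{-m}U$ for any object $U$. We have
$f^{-m}U=T(L^{-1}f^{-m-1}U)$, and hence
$i(\OO,L^{-1}f^{-m-1}U)=\ell_m(U)$. Lemma~\ref{twist}(1), applied to the pair
$L^mW$ and $L^{-1}f^{-m-1}U$, shows that for every object $W$
\begin{equation}\label{step}
|i(W,U_m)-i(W,U_{m+1})|\leq2\,\ell_m(U)\,i(W,L^{-m}).
\end{equation}
Note that $F_1=T^{-1}F$ and $E_0=E$. Use \eqref{step} to pass from $F_1$ to
$F_{k+1}$, and then from $E_0$ to $E_{-k}$. The result is
\begin{align*}
i(E,T^{-1}F)\leq{}&4\sum_{a,b=1}^k\ell_{-a}(E)\,\ell_b(F)\,h(a+b)
+2\sum_{b=1}^k\ell_b(F)\,i(E_{-k},L^{-b})\\
&+2\sum_{a=1}^k\ell_{-a}(E)\,i(L^a,F_{k+1})+i(E_{-k},F_{k+1}).
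\end{align*}
By \eqref{choice} the first term is at most $\frac\eta4\ell_0(E)\ell_0(F)$.
Now $E_{-k}=L^kf^kE$ and $F_{k+1}=L^{-k-1}f^{-k-1}F$. So Lemma~\ref{upper},
\eqref{left} and \eqref{right} bound each of the other three terms by
$Ck^n\Lambda^{-k}\ell_0(E)\ell_0(F)$. For large $k$ this proves \eqref{claim}.
\end{proof}

\section{A hyperbolic complex for $\Aut(D)$}

Let $M$ be the set of nonzero objects of $D$ up to isomorphism and shift. Put
$K=2K_0+n$ and
\[
A^-=\{E:\pi(E)\leq-K\},\qquad A^+=\{E:\pi(E)\geq K\},\qquad z=\OO.
\]
We will check the axioms of Section 2 for this annulus. The first axiom needs
a finiteness statement.

\subsection{Autoequivalences of bounded size}

\begin{prop}\label{finite}
For every $b$ there are only finitely many $g\in G$ with $i(\GG,g\GG)\leq b$.
In particular, $G$ is countable.
\end{prop}

The boundedness step in the proof also follows from the work of To\"en and
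Vaqui\'e \cite{TV}. We give a direct argument.

\begin{proof}
Let $Y=X\times X$ and $\GG_Y=\GG^\vee\boxtimes\GG$. Every autoequivalence has
the form $\Phi_P$ for some $P\in D^b(Y)$ \cite{Or1}, and
$\Hom^*(\GG_Y,P)=\Hom^*(\GG,\Phi_P\GG)$. Convolution with $P$ is an
autoequivalence of $D^b(Y)$, so
$\Hom^*(P,P)\cong\Hom^*(\OO_\Delta,\OO_\Delta)$. Thus $P$ is indecomposable,
and
\[
\Ext^1(P,P)\cong H^1(X,\OO)\oplus H^0(X,T_X)=0.
\]
The vanishing holds because $T_X\cong\Omega^{n-1}$ and
$h^{0,1}=h^{0,n-1}=0$. We must show that there are finitely many such $P$, up
to shift, with $\dim\Hom^*(\GG_Y,P)\leq b$.

Call a set of objects \emph{bounded} if its members occur among the derived
fibers of one perfect complex on $Y\times S$, with $S$ of finite type. We use
three standard facts.
\begin{itemize}
\item The cones of all morphisms between members of two bounded sets form a
bounded set. (Stratify the base so that the relative $\Hom$ is a vector bundle
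compatible with base change, and pass to its total space.)
\item The cohomology sheaves of the members of a bounded set form a bounded
set, by generic flatness.
\item The direct summands of the members of a bounded set of sheaves form a
bounded set. (They have bounded regularity and finitely many Hilbert
polynomials; see \cite[Section 1.7]{HL}.)
\end{itemize}

The structure sheaf of the diagonal of $Y$ is a summand of an object built by
finitely many cones from shifts of $\GG_Y^\vee\boxtimes\GG_Y$. So $P$ is a
summand of an object $P'$ built by the same pattern of cones from shifts of
$\Hom^*(\GG_Y,P)\otimes\GG_Y$. Hence the number of nonzero cohomology sheaves
of $P$ is bounded in terms of $b$. Ext groups between sheaves on $Y$ vanish
above degree $2n$, and $P$ is indecomposable. So the degrees of consecutive
nonzero cohomology sheaves differ by at most $2n$. After a shift, all of them
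lie in a fixed interval. There are then only finitely many possibilities for
the graded vector space $\Hom^*(\GG_Y,P)$. The three facts show in turn that
$P'$, the cohomology sheaves of $P$, and finally $P$ lie in bounded sets.

So the objects $P$ are fibers of a perfect complex $\KK$ on some $Y\times S$.
Suppose $\KK_s\cong P$. Let $Q$ be the derived pushforward to $S$ of
$R\mathcal Hom(P\boxtimes\OO_S,\KK)$. Near $s$, represent $Q$ by a finite
complex of free modules whose differentials vanish at $s$. Its term of degree
$1$ is zero, because $\Ext^1(P,P)=0$. Therefore the isomorphism $P\to\KK_s$
extends to a morphism over a neighborhood of $s$. Since $Y$ is proper, this
morphism is an isomorphism over a smaller neighborhood. Thus the sets
$\{s:\KK_s\cong P\}$ are open and pairwise disjoint. As $S$ is Noetherian,
there are only finitely many of them.
\end{proof}

\subsection{Verification of (A1) and (A2)}

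\begin{lemma}\label{A1}
For all $E,F\in M$ there are only finitely many $g\in G$ such that $gA$
separates $E$ from $F$.
\end{lemma}

\begin{proof}
We may assume that there is such a $g$ and, after translating, that
$E\in A^-$ and $F\in A^+$. We first show that $E$ and $F$ fill, in the sense
that
\begin{equation}\label{fill}
|W|\leq C\max\{i(E,W),i(F,W)\}\qquad\text{for all }W\in M.
\end{equation}
Suppose $\pi(W)\geq0$. For $-K_0-n\leq j\leq-K_0$, parts (1) and (3) of
Proposition~\ref{product} give $i(E,W)\geq\ell_j(W)$. These $n+1$ objects
$S_j$ generate $D$, so \eqref{fill} follows from \eqref{thick}. If
$\pi(W)\leq0$, use $F$ and $K_0\leq j\leq K_0+n$ instead.

Now let $gA$ separate $E$ from $F$, and let $0\leq j\leq n$.
Proposition~\ref{product} applies to $g^{-1}E$ and $g^{-1}F$ at $j$. It gives
\[
i(E,F)\geq\tfrac\eta2\,i(E,gS_j)\,i(F,gS_j)
\geq\max\{i(E,gS_j),\,i(F,gS_j)\}.
\]
By \eqref{fill}, $|gS_j|\leq C\,i(E,F)$. Since $S_0,\dots,S_n$ generate $D$,
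\[
i(\GG,g\GG)=i(g^{-1}\GG,\GG)\leq C\sum_{j=0}^n|gS_j|\leq C\,i(E,F).
\]
Proposition~\ref{finite} finishes the proof.
\end{proof}

\begin{lemma}\label{A2}
No two annuli cross.
\end{lemma}

\begin{proof}
Suppose an annulus separates $\{E_1,E_2\}$ from $\{E_3,E_4\}$. Translate it to
$A$ or its reverse and apply Proposition~\ref{product} at $j=0$. The four
factors $\ell_0(E_l)$ cancel from the crossratio, and we obtain
\[
i(E_1,E_3)\,i(E_2,E_4)>0\qquad\text{and}\qquad
\frac{i(E_1,E_2)\,i(E_3,E_4)}{i(E_1,E_3)\,i(E_2,E_4)}\leq\frac14.
\]
If two annuli cross, we can choose the $E_l$ so that the first separates
$\{E_1,E_2\}$ from $\{E_3,E_4\}$ and the second separates $\{E_1,E_3\}$ from
$\{E_2,E_4\}$. Then this crossratio and its reciprocal are both at most
$\frac14$, which is impossible.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Lemmas~\ref{A1} and~\ref{A2}, Section 2 yields a connected hyperbolic graph
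$\X$ with vertex set $M$. The three listed properties are
Propositions~\ref{log}, \ref{lox} and \ref{wpd} below.

A group is acylindrically hyperbolic if it is not virtually cyclic and acts on
a hyperbolic space with a WPD element of positive translation length
\cite[Theorem 1.2]{Os}. Tensoring with $L$ has infinite order in $G$ and fixes
the vertex given by a skyscraper sheaf. So it has no nontrivial power in
common with $f$, and $G$ is not virtually cyclic.
\end{proof}

\subsection{Orbits}

\begin{prop}\label{log}
$d(E,F)\leq1+\log_2\max\{1,i(E,F)\}$.
\end{prop}

\begin{proof}
Let $B_1<\dots<B_m$ separate $E$ from $F$, with $m\geq1$. Let $z_l$ be a
center of $B_l$ and put $z_{m+1}=F$. Then $B_l$ separates $E$ from $z_{l+1}$.
By Proposition~\ref{product},
\[
i(E,z_{l+1})\geq\tfrac\eta2\,i(E,z_l)\,i(z_l,z_{l+1})\geq2\,i(E,z_l),
\]
and $i(E,z_1)\geq1$. So $i(E,F)\geq2^m$. Now use \eqref{qi}.
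\end{proof}

Thus the nonzero objects of a subcategory with nonzero orthogonal span a set
of diameter at most $2$, and the stabilizer of a nonzero such subcategory has
bounded orbits. An example is the subcategory of objects supported on a
nonempty proper closed subset of $X$.

\begin{prop}\label{lox}
The element $f$ has positive translation length in $\X$.
\end{prop}

\begin{proof}
Since $f^jA=(\{\pi\leq j-K\},\{\pi\geq j+K\})$, we have $f^jA<f^{j+2K}A$.
Therefore $f^KA<f^{3K}A<\dots<f^{(2m-1)K}A$ is a chain separating $\OO$ from
$f^{2mK}\OO$, and $\rho(\OO,f^{2mK}\OO)\geq m$. Apply \eqref{qi}.
\end{proof}

Let $\mathcal S_b$ be the graph whose vertices are the spherical objects
(respectively $\mathbb P$-objects) up to shift, with an edge whenever
$i(E,F)\leq b$. This is the most literal analog of the curve graph. By
Proposition~\ref{log} the inclusion $\mathcal S_b\to\X$ is Lipschitz. So for
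$b\geq h(1)$ the component of $\OO$, which contains the axis $(S_j)$, has
infinite diameter.

\begin{question}
Is this component hyperbolic when $b$ is large? How does $\X$ depend on $L$?
\end{question}

\subsection{WPD}

An element $g$ with positive translation length \emph{satisfies WPD} if for
every vertex $x$ and every $r$ there is $m$ such that only finitely many
elements of $G$ move both $x$ and $g^mx$ by at most $r$. In view of
\eqref{qi}, the following proposition shows that this holds for all such $g$.

\begin{prop}\label{wpd}
Let $r\geq0$ be an integer and suppose $\rho(E,F)\geq2r+3$. Then the set
\[
\{g\in G:\rho(E,gE)\leq r,\ \rho(F,gF)\leq r\}
\]
is finite.
\end{prop}

\begin{proof}
Choose a chain $B_1<\dots<B_{2r+3}$ separating $E$ from $F$, and let
$B=B_{r+2}$. For $g$ in the set, Lemma~\ref{chains}(1) gives $g^{-1}E\in B^-$
and $g^{-1}F\in B^+$. So $gB$ separates $E$ from $F$. Since $B$ is a fixed
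translate of $A$ or of its reverse, Lemma~\ref{A1} leaves finitely many
choices for $g$.
\end{proof}

\begin{question}
Is the action on $\X$ acylindrical?
\end{question}

\subsection{Application to normal subgroups and quasi-homomorphisms}

An acylindrically hyperbolic group has nontrivial free normal subgroups and is
SQ-universal, meaning that every countable group embeds in one of its
quotients \cite{DGO}. Its space $\widetilde{QH}$ of quasi-homomorphisms,
modulo bounded functions and homomorphisms, is infinite-dimensional
\cite{BFu,Os}. Its infinite normal subgroups are again acylindrically
hyperbolic \cite[Corollary 1.5]{Os}.

\begin{cor}
The group $\Aut(D)$ is SQ-universal, and
$\dim\widetilde{QH}(\Aut(D))=\infty$. The group $G$ has nontrivial free normal
subgroups. If $n$ is even, the image in $G$ of the group of autoequivalences
acting trivially on $H^*(X,\mathbb Q)$ is acylindrically hyperbolic.
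\end{cor}

\begin{proof}
SQ-universality and $\dim\widetilde{QH}=\infty$ pass from $G$ to its extension
$\Aut(D)$. For the last statement it is enough to see that this normal
subgroup is infinite. When $n$ is even it contains $T^2$ \cite{ST,HT}. The
twist $T$ shifts $\OO$ nontrivially and fixes every object $F$ with
$i(\OO,F)=0$. There is a nonzero such object, namely a line bundle without
cohomology on a smooth curve in $X$. So no nontrivial power of $T$ is a shift.
\end{proof}

For K3 surfaces this last group is the subject of Bridgeland's conjecture
\cite{Br}, which we have not used.

\begin{remark}
Some hypothesis on the canonical bundle is necessary. If $\omega_X$ is not
torsion, the Serre functor is central and has infinite order modulo shifts.
But acylindrically hyperbolic groups have finite center \cite{Os}.
\end{remark}

\subsection{Application to entropy}

The \emph{entropy} of $g$ is $\lim\frac1m\log i(\GG,g^m\GG)$ \cite{DHKK}. For
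a pseudo-Anosov map, intersection numbers of any two curves grow at the rate
given by the entropy. The same is true here.

\begin{prop}\label{pA}
Suppose $g\in G$ has positive translation length in $\X$. Then $g$ has
positive entropy, and for all nonzero $E,F\in D$ there is $c>0$ such that
\[
c\,i(\GG,g^m\GG)\leq i(E,g^mF)\leq c^{-1}\,i(\GG,g^m\GG)
\]
for all large $m$.
\end{prop}

\begin{proof}
Positivity follows from Proposition~\ref{log}, and the upper bound from
\eqref{thick}.

Let $y_m=g^mF$ and $r=\rho(\GG,E)$. The sequence $y_m$ is a quasi-geodesic, so
it converges at infinity. Choose $m_0$ such that
$(\GG|y_my_{m_0})\geq r+5$ for all $m\geq m_0$. Let $B_1<\dots<B_p$ be a
longest chain separating $\GG$ from $y_{m_0}$, and put $B=B_{r+2}$. Then
$E\in B^-$ by Lemma~\ref{chains}(1). Also $y_m\in B^+$ for $m\geq m_0$.
Otherwise $y_m\in B_{r+3}^-$, so $(\GG y_m|y_{m_0})\geq p-r-2$, and
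Lemma~\ref{chains}(2) would give $(\GG|y_my_{m_0})\leq r+4$.

Let $w$ be a center of $B$. By Proposition~\ref{product}, for $m\geq m_0$,
\[
i(E,y_m)\geq i(w,y_m)\qquad\text{and}\qquad
i(\GG,y_m)\leq3\,i(\GG,w)\,i(w,y_m).
\]
So $i(E,g^mF)\geq c_1\,i(\GG,g^mF)$ for some $c_1>0$. The same argument for
$g^{-1}$ gives
$i(\GG,g^mF)=i(F,g^{-m}\GG)\geq c_2\,i(\GG,g^{-m}\GG)=c_2\,i(\GG,g^m\GG)$
for large $m$.
\end{proof}

\begin{cor}
Let $\mu$ be a probability measure whose support generates $G$ as a semigroup.
With probability tending to $1$ as $m\to\infty$, a product of $m$ independent
$\mu$-random elements satisfies the conclusions of Proposition~\ref{pA}.
\end{cor}

\begin{proof}
By Proposition~\ref{quasi}, the orbit $G\cdot\OO$ spans a connected hyperbolic
graph that is quasi-isometrically embedded in $\X$. This graph is countable.
The action on it is non-elementary, since $f$ satisfies WPD and $G$ is not
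virtually cyclic \cite{BFu}. For a non-elementary random walk of a countable
group on a separable hyperbolic space, the translation length is positive with
probability tending to $1$ \cite[Theorem 1.4]{MT}.
\end{proof}

\subsection{Dictionary}

We close by listing the counterparts of our objects in the two classical
settings.

\begin{center}
\renewcommand\arraystretch{1.4}
\begin{tabular}{|c|c|c|}
\hline
Mapping class group & $Out(F_n)$ & $\Aut(D)/\Z[1]$\\ \hline\hline
multicurve & tree or current & nonzero object\\ \hline
intersection number & length pairing & $\dim\Hom^*$\\ \hline
hyperbolic length & length in a fixed graph & $|E|$\\ \hline
Dehn twist & Dehn twist automorphism & spherical or $\mathbb P$-twist\\ \hline
pseudo-Anosov map & fully irreducible element & $T\circ(L^{-1}\otimes\,\cdot\,)$\\ \hline
subsurface & free factor & subcategory $\mathcal C$, $\mathcal C^\perp\neq0$\\ \hline
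\end{tabular}
\end{center}

\end{document}
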